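\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

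\title{Explicit Self-Dual Lattices with Linear Minimum Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of constructing self-dual (unimodular) lattices without short vectors. Conway and Thompson showed by averaging that such lattices exist in dimension $n$ with minimum squared length proportional to $n$, whereas the known efficient constructions reach order $\sqrt n$. We give a deterministic polynomial-time construction that achieves linear growth, which is the best possible order, in every sufficiently large dimension. The lattices are even whenever $8$ divides $n$, and their normalized second moment can be made arbitrarily close to the optimal value $1/(2\pi e)$. As with low density Construction-A (LDA) lattices, we attach labels to parity checks obtained from expander graphs, but our labels come from a number field and are not random. To obtain them, we show that totally real number fields of bounded root discriminant can be constructed in time polynomial in the degree. This also answers a question of Peikert and Rosen.
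\end{abstract}

\section{Introduction}\label{sec:intro}

Many applications call for a lattice that is a dense packing and whose dual is also a dense packing. Such lattices show that the transference theorems of the geometry of numbers are tight~\cite{Ban}, and they give abelian varieties without short periods~\cite{BS}. They are also sought in cryptography based on lattice isomorphism~\cite{DvW}. The classical form of the problem asks for a lattice that is equal to its dual. In dimension $n$, such a lattice has a nonzero vector of squared length $O(n)$, by Minkowski's theorem. Conway and Thompson proved that the minimum squared length can be as large as $(1-o(1))n/(2\pi e)$; see~\cite[Ch.~II, \S 9]{MH}. Their proof averages over a genus of lattices, and does not give an efficient way of finding one.

Explicit constructions have remained far from this bound. The self-dual Barnes--Wall lattices have minimum squared length $\sqrt{n/2}$~\cite{BW,CS}, and we know of no published deterministic polynomial-time construction of self-dual lattices with a larger order of growth. If the dual is ignored, then algebraic curves give lattices whose packing radius is within a constant factor of optimal~\cite{LT,RT}. These lie inside $\Z^n$ or a similar product lattice, so their duals contain very short vectors. A recent survey of structured lattices can be found in~\cite{FHN}.

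There is one classical structured source of lattices that are dense together with their duals, namely rings of integers of number fields of bounded root discriminant. Such fields exist by the theorem of Golod and Shafarevich~\cite{GS}, and they have been used for sphere packings~\cite{LT}, codes~\cite{Gur}, and worst-case to average-case reductions~\cite{PR}. The difficulty is to compute them. Peikert and Rosen~\cite{PR} asked for an efficient construction, and noted that even root discriminant $O(n^{2/3-\epsilon})$ in degree $n$ would be useful.

Also related is the work of Vatedka and Kashyap~\cite{VK} on the LDA lattices of di~Pietro \emph{et al.}~\cite{dPZB}. They proved that a random LDA lattice and its dual are both good for packing, even though the dual code has words of constant Hamming weight. Their argument divides the work between two parts of the parity check matrix. A fixed expander, the skeleton, controls the supports of vectors. Random labels, taken modulo a prime that grows polynomially in $n$, make the nonzero combinations of checks long.

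In this paper, we likewise use a skeleton and labels, but no randomness. The skeleton is a cascade of expanders, with moduli that grow up to a polynomial in $n$. Each check receives a label from a module over a number field, and the arithmetic--geometric mean inequality replaces the union bound. The labels are also chosen to make the checks mutually orthogonal, and this yields a self-dual lattice. We obtain, in deterministic polynomial time, self-dual lattices of minimum squared length $\Omega(n)$ that are nearly optimal for mean squared error (MSE) quantization.

The main new ingredient is a polynomial-time construction of the number fields. We search a class field tower only up to degree $O(\log n)$, and then adjoin logarithmically many square roots at once. If only the minimum distance is of interest and $n$ is a power of two, then this step and a short gluing argument suffice (Corollary~\ref{cor:pow2}). The skeleton is what allows us to reach every dimension and to confine the number field to a small fraction of the coordinates, as required for quantization.

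Several of our tools are old. The use of abelian extensions of very large degree to keep discriminants small goes back to Scholz~\cite{Scholz}, and Hajir~\cite{Hajir} showed that class groups can have linearly growing rank along a tower. Lattices defined by trace forms are surveyed in~\cite{Bayer}, and our use of four squares follows Zarhin's trick~\cite{Zarhin}. The skeleton combines Construction~D$'$~\cite{CS} with a cascade in the manner of Spielman~\cite{Spielman}, and the final step is a form of Kneser's neighbour construction~\cite{Kneser}.

Section~\ref{sec:notation} fixes our notation. The lattices are defined in Section~\ref{sec:construction}, which ends with the main result, Theorem~\ref{thm:main}. Section~\ref{sec:prelim} collects some lemmas, and Section~\ref{sec:fields} constructs the number fields. Self-duality, the minimum norm and MSE quantization are treated in Sections~\ref{sec:dual}, \ref{sec:min} and~\ref{sec:mse}, respectively. Section~\ref{sec:remarks} discusses consequences and limitations. Two technical proofs are deferred to the appendices.

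\section{Notation and Basic Definitions}\label{sec:notation}

\subsection{Notation}
For a number field $F$, we write $\cO_F$ for the ring of integers, $\fD_F$ for the different, and $\disc(F)$ for the absolute value of the discriminant. The trace and the absolute norm are denoted by $\Tr$ and $\Nm$. Thus $\fD_F^{-1}=\{x\in F:\Tr(x\cO_F)\subset\Z\}$ and $\Nm(\fD_F)=\disc(F)$. The \emph{root discriminant} is $\rd(F):=\disc(F)^{1/[F:\Q]}$. Standard facts about these objects can be found in~\cite{Neu}.

For vectors $x,y$ over a commutative ring, $x\cdot y:=\sum_i x_iy_i$. The inner product of a Euclidean space is written $\ip xy$, and $\|x\|^2:=\ip xx$. The symbol $\oplus$ between lattices denotes an orthogonal sum. In a graph, $N(S)$ is the set of neighbours of $S$.

\subsection{Basic Definitions}
Let $\Lambda$ be a full-rank lattice in an $n$-dimensional Euclidean space, and let $\vol(\Lambda)$ be the volume of a fundamental region. Its dual is $\Lambda^*:=\{y:\ip y\Lambda\subset\Z\}$. We call $\Lambda$ \emph{integral} if $\Lambda\subset\Lambda^*$, and \emph{self-dual} if $\Lambda=\Lambda^*$. An integral lattice is self-dual if and only if its volume is $1$. A lattice is \emph{even} if all its squared lengths are even integers, and it is then integral. Even self-dual lattices exist only if $8\mid n$, the first being $E_8$.

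The \emph{minimum norm} and the \emph{covering radius} are
\[
\mu(\Lambda):=\min_{x\in\Lambda\setminus\{0\}}\|x\|^2,\qquad r_{\rm cov}(\Lambda):=\max_x\dist(x,\Lambda).
\]
Banaszczyk~\cite{Ban} proved that every $n$-dimensional lattice satisfies
\begin{equation}\label{eq:ban}
r_{\rm cov}(\Lambda)^2\,\mu(\Lambda^*)\le n^2/4.
\end{equation}
If $\vol(\Lambda)=1$, then the \emph{normalized second moment} is
\[
G(\Lambda):=\frac1n\,\bE[\dist(X,\Lambda)^2],
\]
where $X$ is uniform modulo $\Lambda$, or equivalently modulo any full-rank sublattice of $\Lambda$. Comparison with a ball shows that $G(\Lambda)>1/(2\pi e)$.

All algorithms in this paper are deterministic. To construct a lattice is to output a Gram matrix for it. To construct a number field $F$ is to output the multiplication table of a $\Z$-basis of $\cO_F$.

\section{The Family of Lattices}\label{sec:construction}

Fix a rational $\epsilon\in(0,1)$, and put $\theta:=2^{-26}\epsilon$. We assume throughout that $n$ is sufficiently large in terms of $\epsilon$. Let $k$ be the largest power of two not exceeding $\theta n$, and let $t:=n-8k$. The skeleton will act on $t$ coordinates, and the labels will occupy the remaining $8k$.

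\subsection{The Skeleton}
We use the following special case of the explicit lossless expanders of Capalbo, Reingold, Vadhan and Wigderson.

\begin{lemma}[\cite{CRVW}]\label{lem:exp}
There are absolute constants $\Delta\in\Z^+$ and $\gamma\in(0,1)$ such that, for every $i\ge1$, one can construct in time $2^{O(i)}$ a bipartite multigraph with $2^i$ variable nodes, each of degree $\Delta$, and $2^{i-1}$ check nodes, in which every set $S$ of at most $\gamma2^i$ variable nodes satisfies $|N(S)|\ge\frac34\Delta|S|$.
\end{lemma}

Let $B_i$ be the $2^{i-1}\times2^i$ matrix of edge multiplicities of this graph. Put $\tau:=\lceil\log_2n\rceil$, and define
\[
H_i:=B_{\tau-i+1}\cdots B_{\tau-1}B_\tau,\qquad 1\le i\le\tau.
\]
The matrix $H_i$ has $2^{\tau-i}$ rows. We apply it to vectors in $\Z^t$ by padding them with zeros.

Let $s$ and $i_0$ be the least integers with $9^s\ge2\Delta$ and $2^{i_0}\ge64s/\theta$. For $v=1,\ldots,\tau-i_0$, each row of $H_{i_0+v}$, restricted to its first $t$ entries, is used as a parity check modulo $3^{sv}$. List all these checks as $h_1,\ldots,h_J\in\Z^t$, with moduli $3^{a_1},\ldots,3^{a_J}$, in such an order that $a_1\ge\cdots\ge a_J$. Then,
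\begin{equation}\label{eq:budget}
J\le\sum_{j=1}^Ja_j\le\sum_{v\ge1}sv\,2^{\tau-i_0-v}=2s\,2^{\tau-i_0}\le\frac{\theta n}{16}\le\frac k8.
\end{equation}
We set $P:=9^{a_1}$, and note that $P\le(2n)^{4s}$.

\subsection{The Labels}
Let
\[
d_0:=2\cdot5\cdot7\cdot11\cdot13\cdot17\cdot19\cdot23=74364290.
\]

\begin{definition}\label{def:adm}
A totally real number field $M$ containing $\sqrt{d_0}$ is \emph{admissible} if
\begin{enumerate}
\item[(F1)] $24\sqrt{d_0}\in\fD_M$, and
\item[(F2)] the completion of $M$ at each prime above $3$ has degree at most $8$ over $\Q_3$.
\end{enumerate}
\end{definition}

Taking norms in (F1) gives $\rd(M)\le24\sqrt{d_0}<2^{18}$. Theorem~\ref{thm:fields} will provide an admissible field $M$ of degree $k$. We write $\cO:=\cO_M$ and $\fD:=\fD_M$.

Put $\ell:=96d_0$, so that $\ell\in4\fD$ by (F1). Write $\ell-1$ as a sum of four squares. Multiplication by the corresponding quaternion is a $4\times4$ integer matrix $Q$ with $Q^TQ=(\ell-1)I$. Since $M$ is totally real, the form
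\[
\ip xy:=2\Tr(x\cdot y),\qquad x,y\in M^8,
\]
makes $M^8\otimes_\Q\R$ a Euclidean space of dimension $8k$. It satisfies $\ip{\alpha x}y=\ip x{\alpha y}$ for $\alpha\in M$. The \emph{label lattice} is the $\cO$-module
\begin{equation}\label{eq:U}
U:=\big\{(u,\,Qu+w):\ u\in((2\fD)^{-1})^4,\ w\in\cO^4\big\}.
\end{equation}

Factor $3\cO=\prod_i\fq_i$, where the $\fq_i$ are powers of distinct prime ideals. By (F2), we have $\Nm(\fq_i)\le3^8$, so there are at least $k/8\ge J$ factors. We assign $\fq_j$ to the $j$th check, and define
\begin{equation}\label{eq:a}
\fa:=\prod_{j=1}^J\fq_j^{a_j}.
\end{equation}
By (\ref{eq:budget}), $\Nm(\fa)\le3^k$. Lemma~\ref{lem:pairs} will provide vectors $e_j,f_j\in U$, $1\le j\le J$, such that
\begin{equation}\label{eq:pairs}
\ip{e_i}{e_j}\equiv\ip{f_i}{f_j}\equiv0,\quad \ip{e_i}{f_j}\equiv\delta_{ij}\pmod P,\qquad 3^{-a_j}e_j,\ 3^{-a_j}f_j\in\fa^{-1}U.
\end{equation}

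\subsection{The Lattice $\Lambda_n$}
Fix an even self-dual lattice $A_0$ with $G(A_0)\le\frac1{2\pi e}+\frac\epsilon4$ (Lemma~\ref{lem:inner}). It depends only on $\epsilon$, and we denote its dimension by $b$. Let $A$ be the $t$-dimensional orthogonal sum of $\lfloor t/b\rfloor$ copies of $A_0$ and a lattice of dimension less than $b$. The latter is a sum of copies of $E_8$ if $8\mid n$, and a sum of copies of $\Z$ otherwise.

Fix bases of $A_0$, $E_8$ and $\Z$, and let $z(x)\in\Z^t$ be the resulting coordinate vector of $x\in A$. If $c_0>0$ is the least eigenvalue of the three Gram matrices, then
\begin{equation}\label{eq:c0}
\|x\|^2\ge c_0\,\|z(x)\|^2.
\end{equation}
Since $A$ is self-dual, there are $\hat h_j\in A$ with $\ip x{\hat h_j}=h_j\cdot z(x)$ for all $x\in A$.

Let $L:=A\oplus U$. The \emph{labelled checks} are the vectors
\begin{equation}\label{eq:v}
v_j:=\hat h_j+e_j-\sum_{i<j}\ip{\hat h_i}{\hat h_j}f_i-\frac{P+1}2\ip{\hat h_j}{\hat h_j}f_j\in L,\qquad 1\le j\le J.
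\end{equation}
They serve both as parity checks and as generators. We define
\begin{equation}\label{eq:Lambda}
\Gamma:=\sum_{j=1}^J\Z\,3^{-a_j}v_j,\qquad L_0:=\{x\in L:\ip x\Gamma\subset\Z\},\qquad \Lambda_n:=L_0+\Gamma.
\end{equation}

Our main result is the following.

\begin{theorem}\label{thm:main}
For every rational $\epsilon\in(0,1)$ there is a $c>0$ such that, for all sufficiently large $n$, the $n$-dimensional lattice $\Lambda_n$ has the following properties.
\begin{enumerate}
\item It is self-dual, it is even if $8\mid n$, and it can be constructed deterministically in time $n^{O(1)}$.
\item $\mu(\Lambda_n)\ge cn$.
\item $G(\Lambda_n)\le\frac1{2\pi e}+\epsilon$.
\end{enumerate}
\end{theorem}

The three parts are proved as Theorems~\ref{thm:dual}, \ref{thm:min} and~\ref{thm:mse}. We first establish the facts that were used in defining $\Lambda_n$.

\section{Some Preliminary Lemmas}\label{sec:prelim}

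The first lemma plays the role that the union bound over random labels plays in~\cite{VK}.

\begin{lemma}\label{lem:U}
Let $M$ be admissible of degree $k$. Then $U$ is an even self-dual lattice of dimension $8k$. For every nonzero ideal $\fb\subset\cO$, we have $(\fb U)^*=\fb^{-1}U$ and
\[
\mu(\fb^{-1}U)\ge\frac{2k}{\rd(M)\,\Nm(\fb)^{2/k}}.
\]
\end{lemma}
\begin{proof}
An element of $\fb^{-1}U$ has the form $x=(u,Qu+w)$, where the entries of $u$ lie in $(2\fb\fD)^{-1}$ and those of $w$ lie in $\fb^{-1}$. Using $Q^TQ=(\ell-1)I$ and $\ell\in4\fD$, we get
\begin{equation}\label{eq:xx}
x\cdot x=\ell\,u\cdot u+2\,(Qu)\cdot w+w\cdot w\in\fb^{-2}\fD^{-1}.
\end{equation}
With $\fb=\cO$, this shows that $\|x\|^2=2\Tr(x\cdot x)\in2\Z$, so $U$ is even.

The lattices $\cO$ and $(2\fD)^{-1}$ are dual to each other under the form $2\Tr(\alpha\beta)$, so the product of their volumes is $1$. The map $(u,w)\mapsto(u,Qu+w)$ preserves volume. Hence $\vol(U)=1$, and $U$ is self-dual. It follows that $y\in(\fb U)^*$ if and only if $\fb y\subset U$, i.e., $y\in\fb^{-1}U$.

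If $x\ne0$, then $x\cdot x$ is totally positive. By (\ref{eq:xx}), its norm is at least $\Nm(\fb)^{-2}\disc(M)^{-1}$. The arithmetic--geometric mean inequality gives $\Tr(x\cdot x)\ge k\Nm(x\cdot x)^{1/k}$, and the bound follows.
\end{proof}

For the ideal $\fa$ in (\ref{eq:a}), we obtain
\begin{equation}\label{eq:labelmin}
\mu(\fa^{-1}U)\ge\frac{2k}{9\cdot2^{18}}.
\end{equation}

\begin{lemma}\label{lem:pairs}
Vectors $e_j,f_j\in U$ satisfying (\ref{eq:pairs}) exist. Given $M$ and the ideals $\fq_i$, they can be found in time $n^{O(1)}$.
\end{lemma}
\begin{proof}
We have $P\cO=\prod_i\fq_i^{2a_1}$. Put $\fr_i:=\prod_{l\ne i}\fq_l^{2a_1}$ and $U_i:=\fr_iU/PU$. By the Chinese remainder theorem, $U/PU$ is the direct sum of the $U_i$. For $i\ne l$ we have $\fr_i\fr_l\subset P\cO$, so $U_i$ and $U_l$ are orthogonal modulo $P$. Since $U$ is self-dual, the form is nondegenerate on $U/PU$, and hence on each $U_i$.

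As a direct summand of a free module over the local ring $\Z/P\Z$, the module $U_i$ is free. Its cardinality is $\Nm(\fq_i)^{16a_1}$, so its rank lies between $8$ and $64$. A quadratic form over $\F_3$ in at least three variables has a nontrivial zero. By nondegeneracy and Hensel's lemma, such a zero lifts to some $e\in U_i\setminus3U_i$ with $\ip ee\equiv0\pmod P$. Choose $f'\in U_i$ with $\ip e{f'}\equiv1$, and put $f:=f'-\frac{P+1}2\ip{f'}{f'}e$. Then $\ip ff\equiv0$ and $\ip ef\equiv1$. As $|U_i|\le P^{64}=n^{O(1)}$, such a pair can be found by exhaustive search.

For $i\le J$, let $e_i,f_i\in\fr_iU$ be lifts of $e,f$. The congruences in (\ref{eq:pairs}) then hold. The last condition holds because $\fa\fr_i\subset3^{a_i}\cO$.
\end{proof}

The next lemma is proved in Appendix~B by a moment computation. It is used only in a dimension that depends on $\epsilon$ and not on $n$, so its proof need not be constructive.

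\begin{lemma}\label{lem:inner}
For every $\eta>0$ there is an even self-dual lattice $A_0$ with $G(A_0)\le\frac1{2\pi e}+\eta$.
\end{lemma}

\section{Number Fields of Bounded Root Discriminant}\label{sec:fields}

Recall that an admissible field is totally real and has root discriminant less than $2^{18}$. This section proves the following result.

\begin{theorem}\label{thm:fields}
Given a power of two $k\ge16$, an admissible field of degree $k$, together with the factorization of $3$ in its ring of integers, can be constructed deterministically in time $k^{O(1)}$.
\end{theorem}

We need the Golod--Shafarevich criterion with prescribed splitting.

\begin{lemma}[\cite{GS}; see \cite{TV} for this form]\label{lem:GS}
Let $F$ be a number field and $T$ a finite set of prime ideals. Let $E_T$ be the group of $T$-units, and let ${\rm Cl}_T$ be the class group modulo the classes of the primes in $T$. If
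\[
\dim_{\F_2}{\rm Cl}_T/{\rm Cl}_T^2\ \ge\ 2+2\sqrt{1+\dim_{\F_2}E_T/E_T^2},
\]
then $F$ has an infinite Galois pro-$2$ extension that is unramified at all finite and infinite places, and in which every prime of $T$ splits completely.
\end{lemma}

Let $K_1:=\Q(\sqrt{d_0})$. Its different is $(2\sqrt{d_0})$, and we put $D:=\rd(K_1)=2\sqrt{d_0}$. Since $d_0\equiv2\pmod3$, the ideal $(3)$ is prime in $K_1$. Take $T=\{(3)\}$, so that ${\rm Cl}_T$ is the full class group. Eight primes ramify in $K_1$, so genus theory shows that the class group has $2$-rank at least $6$. We also have $\dim E_T/E_T^2=3$, and Lemma~\ref{lem:GS} applies.

Call a finite extension $K$ of $K_1$ a \emph{seed} if it is totally real, is unramified over $K_1$, and the prime $(3)$ of $K_1$ splits completely in it. A seed of degree $m$ over $\Q$ has different $(2\sqrt{d_0})$ and root discriminant $D$. It has exactly $m/2$ primes above $3$, each of local degree $2$. An infinite pro-$2$ group has an infinite descending chain of open subgroups, each of index $2$ in the preceding one. Hence there is a chain of seeds
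\begin{equation}\label{eq:chain}
K_1\subset K_2\subset K_3\subset\cdots,\qquad[K_j:\Q]=2^j.
\end{equation}

For a seed $K$, let $V(K)\subset K^\times/(K^\times)^2$ be the group of classes of totally positive elements whose valuation is even at every prime not dividing $3$. The following lemma shows that a seed has an admissible extension of exponentially larger degree.

\begin{lemma}\label{lem:kummer}
Let $K$ be a seed of degree $m$. Then $\dim_{\F_2}V(K)\ge m/2$. If $\alpha_1,\ldots,\alpha_r$ represent independent classes of $V(K)$, then $M:=K(\sqrt{\alpha_1},\ldots,\sqrt{\alpha_r})$ is admissible, and its degree is $m2^r$.
\end{lemma}
\begin{proof}
Let $E$ be the group of elements of $K$ that are units outside $3$. By the $S$-unit theorem, $E/E^2$ has dimension $m+m/2$. It embeds in $K^\times/(K^\times)^2$. Positivity at the $m$ real places imposes $m$ linear conditions, and this proves the first claim.

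The field $M$ is totally real, and $[M:K]=2^r$ by Kummer theory. Let $\mathfrak p\mid3$ be a prime of $K$. The group $K_{\mathfrak p}^\times/(K_{\mathfrak p}^\times)^2$ has order $4$, so the completions of $M$ above $\mathfrak p$ have degree at most $4$ over $K_{\mathfrak p}$. This gives (F2).

Every quadratic subextension of $M/K$ is $K(\sqrt\alpha)$ for some $\alpha$ whose class lies in $V(K)$. At any prime $\mathfrak p$, we may multiply $\alpha$ by a square so that it becomes either a unit or a uniformizer, the latter occurring only if $\mathfrak p\mid3$. The polynomial $X^2-\alpha$ has discriminant $4\alpha$. Hence the relative discriminant of $K(\sqrt\alpha)/K$ divides $12\cO_K$.

By the conductor--discriminant formula, the relative discriminant $\mathfrak d_{M/K}$ is the product of the relative discriminants of the $2^r-1$ quadratic subextensions. It therefore divides $12^{2^r}$. The relative different $\fD_{M/K}$ is Galois invariant and has relative norm $\mathfrak d_{M/K}$, so
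\[
\fD_{M/K}^{\,2^r}=\mathfrak d_{M/K}\,\cO_M.
\]
Thus $\fD_{M/K}$ divides $12$, however large $r$ is. Since $\fD_M=\fD_{M/K}\fD_K$, property (F1) follows.
\end{proof}

To find the $\alpha_i$, we do not need to compute units or class groups. Define
\[
\cA(K):=\{\alpha\in\cO_K:\ \alpha\text{ is totally positive and }\Tr(\alpha^2)\le9D^2m\}.
\]

\begin{lemma}\label{lem:small}
If $K$ is a seed of degree $m$, then $|\cA(K)|\le(6D+1)^m$, and every class of $V(K)$ has a representative in $\cA(K)$.
\end{lemma}
\begin{proof}
Embed $K$ in $\R^m$ by its real places $\sigma_1,\ldots,\sigma_m$. A nonzero element of $\cO_K$ has length at least $\sqrt m$, by the arithmetic--geometric mean inequality. Open balls of radius $\sqrt m/2$ around the points of $\cO_K$ are therefore disjoint. Comparing volumes shows that at most $(6D+1)^m$ points of $\cO_K$ have length at most $3D\sqrt m$.

Let $\alpha$ represent a class of $V(K)$, and write $(\alpha)=\fs\fb^2$, where $\fb$ is a fractional ideal and $\fs$ is an integral ideal dividing $3$. The lattice $\fb^{-1}$ has volume $D^{m/2}/\Nm(\fb)$. The closed box defined by $|y_i|\le\sqrt{3D/\sigma_i(\alpha)}$ for $1\le i\le m$ has volume
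\[
\frac{2^m(3D)^{m/2}}{\Nm(\fs)^{1/2}\Nm(\fb)}\ \ge\ 2^m\,\frac{D^{m/2}}{\Nm(\fb)}.
\]
By Minkowski's theorem, it contains a nonzero $\beta\in\fb^{-1}$. Then $\alpha\beta^2\in\fs\subset\cO_K$, and all the conjugates of $\alpha\beta^2$ lie in $(0,3D]$.
\end{proof}

Lemma~\ref{lem:small} reduces both the search for a seed and the search for the $\alpha_i$ to lists of size $2^{O(m)}$. The resulting algorithm is described in Appendix~A, where we prove the following statement.

\begin{lemma}\label{lem:alg}
Given a power of two $m\ge2$ and an integer $0\le r\le m/2$, one can compute in time $2^{O(m)}$ a seed $K$ of degree $m$, representatives $\alpha_1,\ldots,\alpha_r$ of independent classes of $V(K)$, the ring of integers of $K(\sqrt{\alpha_1},\ldots,\sqrt{\alpha_r})$, and the factorization of $3$ in this ring.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:fields}]
Let $m$ be the least power of two with $m\ge2\log_2k$. Then $m<4\log_2k\le k$, and $r:=\log_2(k/m)$ is an integer between $0$ and $m/2$. Lemma~\ref{lem:alg} constructs a field in time $2^{O(m)}=k^{O(1)}$. By Lemma~\ref{lem:kummer}, it is admissible and has degree $k$.
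\end{proof}

Theorem~\ref{thm:fields} and Lemma~\ref{lem:U} with $\fb=\cO$ give a numerical constant in dimensions that are powers of two.

\begin{corollary}\label{cor:pow2}
For every power of two $n\ge128$, an even self-dual lattice of dimension $n$ and minimum norm at least $2^{-20}n$ can be constructed deterministically in time $n^{O(1)}$.
\end{corollary}

\section{Self-Duality}\label{sec:dual}

We return to the lattice $\Lambda_n=L_0+\Gamma$ defined in (\ref{eq:Lambda}).

\begin{theorem}\label{thm:dual}
The lattice $\Lambda_n$ is self-dual, and it is even if $8\mid n$. It can be constructed in time $n^{O(1)}$.
\end{theorem}
\begin{proof}
From (\ref{eq:pairs}) and (\ref{eq:v}), we have, modulo $P$,
\begin{align*}
\ip{v_i}{v_j}&\equiv\ip{\hat h_i}{\hat h_j}-\ip{\hat h_i}{\hat h_j}\ip{e_i}{f_i}\equiv0\qquad(i<j),\\
\ip{v_j}{v_j}&\equiv\ip{\hat h_j}{\hat h_j}-(P+1)\ip{\hat h_j}{\hat h_j}\equiv0.
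\end{align*}
Since $3^{a_i+a_j}$ divides $P$, all inner products within $\Gamma$ are integers. The lattice $L=A\oplus U$ is self-dual by Lemma~\ref{lem:U}. By the definition of $L_0$, it follows that $\Lambda_n$ is integral, and that
\begin{equation}\label{eq:cap}
\Gamma\cap L=\Gamma\cap L_0.
\end{equation}
Moreover, $L_0=(L+\Gamma)^*$. Therefore,
\[
[\Lambda_n:L_0]=[\Gamma:\Gamma\cap L_0]=[\Gamma:\Gamma\cap L]=[L+\Gamma:L]=[L:L_0].
\]
Hence $\vol(\Lambda_n)=\vol(L)=1$, and $\Lambda_n$ is self-dual.

If $8\mid n$, then $L$ is even. For $x\in\Lambda_n$ we have $3^{a_1}x\in L$, so $P\|x\|^2$ is even. As $P$ is odd and $\|x\|^2$ is an integer, $\|x\|^2$ is even.

The skeleton, the field and the labels are computed in polynomial time by Lemma~\ref{lem:exp}, Theorem~\ref{thm:fields} and Lemma~\ref{lem:pairs}. A basis of $\fD^{-1}$ is obtained by inverting the matrix of the trace form. Bases of $L_0$ and $\Lambda_n$ are then obtained from (\ref{eq:Lambda}) by Hermite normal form computations, which take polynomial time.
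\end{proof}

\section{The Minimum Norm}\label{sec:min}

We treat a vector of $\Lambda_n$ according to whether or not its component in the label coordinates vanishes. The vanishing case is handled by expansion.

\begin{lemma}\label{lem:skeleton}
Let $\delta:=\gamma(2\Delta)^{-i_0-1}$. If $z\in\Z^t\setminus\{0\}$ satisfies $h_j\cdot z\equiv0\pmod{3^{a_j}}$ for all $j$, then $\|z\|^2\ge\delta n$.
\end{lemma}
\begin{proof}
By the weight of an integer vector, we mean its Hamming weight modulo $3$. If $S$ is a nonempty set as in Lemma~\ref{lem:exp}, then $|N(S)|>\Delta|S|/2$, so some check node meets exactly one edge from $S$. Hence $B_i$ sends a vector of weight $w$, where $0<w\le\gamma2^i$, to a vector of weight between $1$ and $\Delta w$.

Suppose that $z'$ has weight $w$ with $0<w\le\gamma2^\tau(2\Delta)^{-i}$. For $0\le l<i$ we have $\Delta^lw\le\gamma2^{\tau-l}$. We can therefore apply the preceding observation to $B_\tau,\ldots,B_{\tau-i+1}$ in turn, and obtain
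\begin{equation}\label{eq:cascade}
H_iz'\not\equiv0\pmod3.
\end{equation}

Now write $z=3^az'$ with $z'\not\equiv0\pmod3$. If $a\ge s(\tau-i_0)$, then $\|z\|^2\ge9^a\ge2^{\tau-i_0}\ge\delta n$. Otherwise, $v:=\lfloor a/s\rfloor+1$ is at most $\tau-i_0$. We have $H_{i_0+v}z\equiv0\pmod{3^{sv}}$ and $a<sv$, so $H_{i_0+v}z'\equiv0\pmod3$. By (\ref{eq:cascade}), the weight of $z'$ exceeds $\gamma2^\tau(2\Delta)^{-i_0-v}$. Since $9^a\ge9^{s(v-1)}\ge(2\Delta)^{v-1}$, we conclude that
\[
\|z\|^2\ge(2\Delta)^{v-1}\gamma\,2^\tau(2\Delta)^{-i_0-v}\ge\delta n.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:min}
We have $\mu(\Lambda_n)\ge cn$, where $c:=\min\{\theta/(9\cdot2^{18}),\ c_0\delta\}$.
\end{theorem}
\begin{proof}
Write a nonzero vector of $\Lambda_n$ as $x+y$, with $x$ in the span of $A$ and $y$ in the span of $U$. By (\ref{eq:Lambda}),
\begin{equation}\label{eq:decomp}
x+y=x_0+\sum_{j=1}^Jn_j3^{-a_j}v_j
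\end{equation}
for some $x_0\in L_0$ and integers $n_j$.

\emph{Case 1: $y\ne0$.} The label component of $3^{-a_j}v_j$ is an integer combination of $3^{-a_j}e_j$ and the vectors $3^{-a_j}f_i$ with $i\le j$. Since $a_i\ge a_j$ for $i\le j$, all of these lie in $\fa^{-1}U$, by (\ref{eq:pairs}). Hence $y\in\fa^{-1}U$. From (\ref{eq:labelmin}) and $2k>\theta n$, we get $\|y\|^2\ge\theta n/(9\cdot2^{18})$.

\emph{Case 2: $y=0$.} Equations (\ref{eq:pairs}) and (\ref{eq:v}) give
\begin{equation}\label{eq:vf}
\ip{v_j}{f_i}\equiv\delta_{ij}\pmod P.
\end{equation}
Take the inner product of (\ref{eq:decomp}) with $f_i$. The left side gives $0$, and the right side gives $n_i3^{-a_i}$ plus an integer. Thus $3^{a_i}\mid n_i$ for every $i$. The sum in (\ref{eq:decomp}) therefore lies in $\Gamma\cap L$, and (\ref{eq:cap}) shows that $x\in L_0$. This means that $x\in A$ and
\[
h_j\cdot z(x)=\ip x{v_j}\equiv0\pmod{3^{a_j}}\quad\text{for all }j.
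\]
Lemma~\ref{lem:skeleton} and (\ref{eq:c0}) now give $\|x\|^2\ge c_0\delta n$.
\end{proof}

\section{MSE Quantization}\label{sec:mse}

Recall that the labels occupy only $8k\le8\theta n$ coordinates. We quantize the other coordinates without regard to the parity checks, and use the label coordinates to cancel the resulting syndrome.

\begin{theorem}\label{thm:mse}
For all sufficiently large $n$, we have $G(\Lambda_n)\le\frac1{2\pi e}+\epsilon$.
\end{theorem}
\begin{proof}
For $x'\in A$, put $u(x'):=-\sum_i\ip{x'}{\hat h_i}f_i\in U$. By (\ref{eq:vf}), $\ip{x'+u(x')}{v_j}\equiv0\pmod P$ for all $j$, so $x'+u(x')\in L_0$. We saw in Case~1 above that the label components of $\Gamma$ lie in $\fa^{-1}U=(\fa U)^*$. Hence $\fa U\subset L_0$, and
\[
x'+u(x')+\fa U\subset\Lambda_n\qquad\text{for every }x'\in A.
\]
By (\ref{eq:ban}) and (\ref{eq:labelmin}),
\[
r_{\rm cov}(\fa U)^2\le\frac{(8k)^2}4\cdot\frac{9\cdot2^{18}}{2k}\le2^{25}k\le\frac{\epsilon n}2.
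\]
Given any point $x+y$, decomposed along the spans of $A$ and $U$, choose $x'\in A$ closest to $x$, and then a point of $u(x')+\fa U$ closest to $y$. This shows that
\[
\dist(x+y,\Lambda_n)^2\le\dist(x,A)^2+\frac{\epsilon n}2.
\]
Both sides are periodic modulo $L_0$, and we average over a fundamental region of $L_0$. The copies of $A_0$ contribute at most $nG(A_0)$. The remaining summands of $A$ contribute at most $b$, because $\Z$ and $E_8$ have covering radius at most $1$. Therefore,
\[
G(\Lambda_n)\le\frac1{2\pi e}+\frac\epsilon4+\frac bn+\frac\epsilon2,
\]
which is at most $\frac1{2\pi e}+\epsilon$ once $n\ge4b/\epsilon$.
\end{proof}

This also completes the proof of Theorem~\ref{thm:main}.

\section{Remarks}\label{sec:remarks}

\subsection{Some Consequences}
Since $\Lambda_n=\Lambda_n^*$, the product of the minimum distances of $\Lambda_n$ and its dual is at least $cn$. This matches, up to a constant factor, the upper bound $n$ that holds for all lattices~\cite{Ban}. By (\ref{eq:ban}), the covering radius of $\Lambda_n$ is at most $1/c$ times its packing radius.

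The lattice $\Lambda_n\oplus\Lambda_n$ is its own dual under the standard symplectic form on $\R^{2n}$. We thus obtain explicit symplectic lattices whose minimum norm has the linear growth that Buser and Sarnak~\cite{BS} established by averaging.

Theorem~\ref{thm:fields} supplies the efficiently constructible fields asked for in~\cite{PR}, with a root discriminant that does not grow with the degree. It uses no unproved hypothesis.

\subsection{Choice of Parameters and Complexity}
Our results settle the order of growth, but not the constant. We are far from the Conway--Thompson value $1/(2\pi e)$, and the constant $c$ in Theorem~\ref{thm:main} decreases with $\epsilon$. In particular, we do not claim that $\Lambda_n$ is good for packing in the sense of~\cite{VK}, which requires the Minkowski--Hlawka ratio of $1/2$. The exponent in the running time is also large, because of the exhaustive searches in Lemmas~\ref{lem:pairs} and~\ref{lem:alg}. We chose the field $K_1$ because Lemma~\ref{lem:GS} is easy to verify for it, and made no attempt to optimize.

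\subsection{Some Open Questions}
We do not have an efficient decoder for $\Lambda_n$. Ducas and van Woerden~\cite{DvW} ask for lattices that can be decoded up to a radius close to Minkowski's bound and that also have dense duals, and our results do not provide this. We also do not know whether $\Lambda_n$ is good for coding over the Gaussian channel, or whether the class field tower can be replaced by a purely combinatorial object.

\section*{Appendix A: Proof of Lemma~\ref{lem:alg}}

We use the following known deterministic algorithms.
\begin{enumerate}
\item[(A1)] Given the multiplication table of an order in a number field and the primes dividing its discriminant, the ring of integers can be computed in polynomial time~\cite{BL}.
\item[(A2)] Given a ring of integers, ideal arithmetic and tests for being a square or totally positive take polynomial time. The primes above a rational prime $p$, and the valuations at them, can be computed in time polynomial in $p$ and the input length~\cite{Len}.
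\item[(A3)] Given a positive definite rational quadratic form on $\Z^m$ and a bound, the set $S$ of vectors on which the form is at most that bound can be listed in time $2^{O(m)}(1+|S|)$ times a polynomial in the input length~\cite{MV,DPV}.
\end{enumerate}

\subsection*{1) Listing $\cA(K)$}
We store a seed $K$ of degree $m$ by a basis $\omega_1,\ldots,\omega_m$ of $\cO_K$ that is LLL-reduced for the trace form. The lengths of the $\omega_i$ are at least $1$, and their product is at most $2^{m^2}D^{m/2}$. The integers $\Tr(\omega_i\omega_j)$ and $\Tr(\omega_i\omega_j\omega_l)$ therefore have $O(m^2)$ bits. They determine the multiplication table by linear algebra, so the table has $m^{O(1)}$ bits, regardless of how $K$ was found.

By (A3) and the count in the proof of Lemma~\ref{lem:small}, the set $\cA(K)$ can be listed in time $2^{O(m)}$. Every $\alpha\in\cA(K)$ has $\Nm(\alpha)\le(3D)^m$, so its norm can be factored by trial division in time $2^{O(m)}$.

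\subsection*{2) Finding a Seed}
We build lists $\cK_j$ of seeds of degree $2^j$, starting from $\cK_1=(K_1)$. For each $K\in\cK_j$ and each nonsquare $\alpha\in\cA(K)$, form the totally real field $K':=K(\sqrt\alpha)$. Every prime dividing the discriminant of the order $\cO_K[\sqrt\alpha]$ divides $d_0\Nm(\alpha)$, so (A1) gives $\cO_{K'}$. We append $K'$ to $\cK_{j+1}$ if $\disc(K')=\disc(K)^2$ and $K'$ has $2^j$ primes above $3$. These two conditions hold exactly when $K'$ is a seed.

We claim that $\cK_j$ contains a copy of the field $K_j$ in (\ref{eq:chain}). Write $K_{j+1}=K_j(\sqrt\alpha)$. Since this extension is totally real and unramified, $\alpha$ is totally positive and has even valuation at every prime. Its class thus lies in $V(K_j)$, and Lemma~\ref{lem:small} allows us to take $\alpha\in\cA(K_j)$. The claim follows by induction.

No list is therefore empty. Counting repetitions, we have
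\[
|\cK_j|\le\prod_{i<j}(6D+1)^{2^i}\le(6D+1)^{2^j}.
\]
All the lists up to degree $m$ are thus computed in time $2^{O(m)}$. Let $K$ be the first field in the last list.

\subsection*{3) Adjoining the Square Roots}
Run through $\cA(K)$, and use (A2) at the primes dividing $\Nm(\alpha)$ to decide whether the class of $\alpha$ lies in $V(K)$. Keep such an $\alpha$ if its product with every subset of the elements already kept, including the empty subset, is a nonsquare. Stop when $r$ elements have been kept. Each candidate needs at most $2^r$ square tests. By Lemmas~\ref{lem:kummer} and~\ref{lem:small}, the procedure finds $\alpha_1,\ldots,\alpha_r$.

The order $\cO_K[\sqrt{\alpha_1},\ldots,\sqrt{\alpha_r}]$ has the basis $\omega_l\prod_{i\in I}\sqrt{\alpha_i}$, where $1\le l\le m$ and $I\subset\{1,\ldots,r\}$. Its rank is $m2^r=2^{O(m)}$. Each structure constant is a coordinate of some $\omega_l\omega_{l'}\prod_{i\in I}\alpha_i$, and has $m^{O(1)}$ bits. Every prime dividing the discriminant of this order divides $d_0\prod_i\Nm(\alpha_i)$, and these primes are already known. Hence (A1) gives the ring of integers, and (A2) gives the factorization of $3$, in time $2^{O(m)}$.\hfill$\square$

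\section*{Appendix B: Proof of Lemma~\ref{lem:inner}}

Let $b=2\kappa$ be a large multiple of $8$. Choose an even self-dual lattice $A_0$ of dimension $b$ at random, each isometry class having probability inversely proportional to its number of automorphisms. By Siegel's formula~\cite[Ch.~VII, \S6]{Serre}, the expected number of vectors of squared length $2j$ is
\[
\frac{(2\pi)^\kappa}{(\kappa-1)!\,\zeta(\kappa)}\sum_{i\mid j}i^{\kappa-1}\ \le\ \frac{2(2\pi)^\kappa j^{\kappa-1}}{(\kappa-1)!}.
\]
The shell $2(j-1)<\|x\|^2\le2j$ has volume $(2\pi)^\kappa(j^\kappa-(j-1)^\kappa)/\kappa!\ge(2\pi)^\kappa j^{\kappa-1}/\kappa!$. Consequently, if $\varphi\ge0$ is a nonincreasing function of $\|x\|$, then
\[
\bE\sum_{x\in A_0\setminus\{0\}}\varphi(x)\le b\int_{\R^b}\varphi(x)\,dx.
\]

Let $\mathcal B$ be the ball of volume $1$ centred at the origin. Its radius $r_b$ satisfies $r_b^2=(1+o(1))b/(2\pi e)$. The functions $\vol(\mathcal B\cap(\mathcal B+x))$ and $e^{-2\pi\|x\|^2}$ have integrals $1$ and $2^{-b/2}$. By Markov's inequality, we can fix $A_0$ such that
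\begin{equation}\label{eq:two}
\sum_{x\in A_0\setminus\{0\}}\vol(\mathcal B\cap(\mathcal B+x))\le3b,\qquad
\sum_{x\in A_0\setminus\{0\}}e^{-2\pi\|x\|^2}\le3b\,2^{-b/2}\le\frac12.
\end{equation}

Let $X$ be uniform modulo $A_0$, and let $\nu$ be the number of lattice points in $X+\mathcal B$. Then $\bE[\nu]=1$, and the first bound in (\ref{eq:two}) gives $\bE[\nu^2]\le1+3b$. By the Cauchy--Schwarz inequality,
\[
\Pr[\dist(X,A_0)\le r_b]\ge\frac1{1+3b}.
\]

Let $Z$ have independent Gaussian coordinates of mean $0$ and variance $1/\pi$. Since $A_0$ is self-dual, Poisson summation shows that the density of $Z$ modulo $A_0$ at a point $y$ is $\sum_{x\in A_0}e^{-2\pi\|x\|^2}\cos(2\pi\ip xy)$. By (\ref{eq:two}), this is at least $1/2$ everywhere. In particular, $\Pr[\dist(Z,A_0)\le r_b]\ge1/(2+6b)$.

Put $\rho:=\bE[\dist(Z,A_0)]$. The function $\dist(\cdot,A_0)$ is $1$-Lipschitz, so Gaussian concentration~\cite{BLM} gives $\Pr[\dist(Z,A_0)\le\rho-u]\le e^{-\pi u^2/2}$ for $u\ge0$. Hence $\rho\le r_b+\sqrt{\ln(2+6b)}$. By the density bound and the Gaussian Poincar\'e inequality,
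\[
\bE[(\dist(X,A_0)-\rho)^2]\le2\,\bE[(\dist(Z,A_0)-\rho)^2]\le\frac2\pi<1.
\]
Therefore,
\[
G(A_0)\le\frac{(\rho+1)^2}b\le\frac{\big(r_b+\sqrt{\ln(2+6b)}+1\big)^2}b,
\]
and the right side tends to $1/(2\pi e)$ as $b\to\infty$.\hfill$\square$

\end{document}
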